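# Beating log log n Passes for Random-Order Streaming Maximal Independent Set

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the problem of finding a maximal independent set (MIS) of an $n$-vertex graph from a stream of its edges, using $O(n\cdot\mathrm{polylog}(n))$ space. When an adversary orders the edges, $\Theta(\log\log n)$ passes are necessary and sufficient. No better algorithm was known for a uniformly random order.

We prove that in random order an *absolute constant* number of passes suffices, with high probability. This determines the pass complexity of random-order semi-streaming MIS up to a constant factor and separates it from the adversarial case.

## 1 Introduction

An independent set is *maximal* if every vertex outside it has a neighbor in it. Finding one is a basic symmetry-breaking task and a subroutine of many graph algorithms. We study it in the semi-streaming model [FKM+05].

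**Definition 1.1.** A *$p$-pass semi-streaming algorithm* knows the vertex set $V=\{1,\dots,n\}$ of a simple graph $G$, reads the list of its edges $p$ times, and keeps $\widetilde O(n):=O(n\cdot\mathrm{polylog}(n))$ bits. In a *random-order* stream, $G$ is arbitrary and the list is a uniformly random permutation of its edges.

For adversarial orders the problem is understood. Luby's algorithm [Lub85] gives $O(\log n)$ passes, which Ahn, Cormode, Guha, McGregor and Wirth [ACG+15] improved to $O(\log\log n)$. After single-pass lower bounds in [ACK19, CDK19], Assadi, Konrad, Naidu and Sundaresan [AKNS24] proved that $\Omega(\log\log n)$ passes are required.

Random order helps for neighboring problems. For maximum matching, Bernstein [Ber20] obtained an almost $2/3$-approximation in one pass, Assadi and Behnezhad [AB21] went beyond $2/3$, and [FHM26] recently reached $1-\varepsilon$. For 2-ruling sets, a relaxation of MIS, Assadi and Dudeja [AD21] gave a one-pass random-order algorithm. For MIS itself, to our knowledge, the best random-order bound was still the $O(\log\log n)$ passes of [ACG+15]. This left open whether the $\log\log n$ barrier comes from the problem or from the order of the stream.

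### 1.1 Our Contributions

We show that it comes from the order.

> **Theorem 1 (Main Result).** There is a semi-streaming algorithm that makes at most $160$ passes over a random-order stream of any graph and, with high probability, outputs a maximal independent set.

Only one of the passes has to be in random order. The algorithm may abort, but it never outputs a wrong answer.

We have not optimized the constant $160$, and we do not determine the smallest possible one. The theorem concerns space and passes only: the subroutine of Section 3 takes exponential time.

### 1.2 Overview of Techniques

**Prior work.** The algorithm of [ACG+15] (see also [GGK+18, Kon18]) samples vertices, stores the edges among them, and runs greedy on the sample. One such round reduces degree $D$ to about $\sqrt D$. The instances of [AKNS24] force many rounds by nesting large sparse induced subgraphs, which are identified only by edges late in the stream.

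Our strategy shares with the matching algorithm of [AB21] the idea of learning from a prefix of the stream. That work asks what the input must look like when the known sparsifier is tight. It shows that the responsible structure is available after a short prefix of a random stream, and it exploits this structure by augmentation. Our argument has a loosely similar outline, with sample-and-greedy as the sparsifier.

**Our work.** Suppose a round that reduces the degree to $\sqrt D$ also leaves only $n/D^{\gamma}$ vertices, for a constant $\gamma>0$. The spare memory then lets $O(\log(1/\gamma))$ further rounds finish. So sample-and-greedy can be slow only if it leaves behind a large set that is much sparser than before. Section 3 shows that a short segment of the stream either finds such a set or rules it out.

We must then dispose of the sets we find, at all $\Theta(\log\log n)$ degree scales together. A segment shows only a small fraction of the edges, so we cannot tell which vertices an independent set dominates. We instead *plan* a random process, to be executed in a later pass, and track upper bounds on the probability that each vertex is undominated.

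Each step of the process augments the independent set by inserting sampled vertices and evicting their neighbors. The planner gives each vertex a *price* that bounds how many vertices rely on it. It keeps the priced vertices sparse, much as [Ber20, AB21] keep edge-degrees bounded, and this makes evictions cheap. Section 4 shows that each step makes constant-factor progress while this sparsity degrades by a constant factor. Hence $\Theta(\log D)$ steps make progress $D^{\Omega(1)}$. Section 5 combines the scales.

## 2 Notation and Preliminaries

**General notation.** We write $e_G(X)$ for the number of edges of $G$ inside $X$, and $\deg_G(v,X)$ for the number of neighbors of $v$ in $X$. For a nonnegative vector $x\in\mathbb R^V$, let $x(X)=\sum_{v\in X}x_v$ and $|x|=x(V)$. The vector $x|_X$ agrees with $x$ on $X$ and is zero elsewhere.

Logarithms are base 2, and $n$ is sufficiently large. "W.h.p." means with probability $1-n^{-c}$ for any desired constant $c$. The *scales* are
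$$\gamma:=2^{-75},\qquad D_1:=(\log n)^{10/\gamma},\qquad D_{k+1}:=D_k^{1.01},$$
up to the first index $K$ with $D_K\ge n$. Thus $K=O(\log\log n)$, and every scale $D$ satisfies $D^\gamma\ge\log^{10}n$ and $D\le n^{1.01}$. We ignore the rounding of parameters to powers of two. With that rounding, all stored numbers are dyadic with $O(\log n)$ bits.

**Random-order streams.** The first pass counts the edges. For the second pass, give each edge an independent uniform *time* in $[0,1]$ and let the edges arrive by time. A *segment at scale $D$* is the next time interval of length $t=D^{-0.01}$.

As in [AB21], segments are simulated by binomial draws. If $m'$ edges remain at time $\tau$, the segment consists of the next $\mathrm{Bin}(m',t/(1-\tau))$ edges. Conditioned on the past, the unread edges have independent uniform times in $(\tau,1]$.

All our segments end before time $1/2$. Let $H$ be the graph of edges with time greater than $1/2$. Let $A$ and $A_G$ be the adjacency matrices of $H$ and $G$.

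### 2.1 Preliminaries

**Probabilistic tools.** We use two standard bounds.

**Proposition 2.1 (Chernoff).** Let $X$ be a sum of independent variables in $[0,B]$ with mean $\mu$. For $\varepsilon\in(0,1]$ and $\mu'\ge\mu$,
$$\Pr[X\le(1-\varepsilon)\mu]\le e^{-\varepsilon^2\mu/2B},\qquad \Pr[X\ge(1+\varepsilon)\mu']\le e^{-\varepsilon^2\mu'/3B}.$$
In particular, $|X-\mu|\le\mu/10+O(B\log n)$ w.h.p.

**Proposition 2.2 (Janson [Jan90]).** Let $X=\sum_\alpha I_\alpha$ have mean $\mu$, where each $I_\alpha$ is a product of some variables from one family of independent Bernoulli variables. Let $\bar\Delta=\sum\mathbf E[I_\alpha I_\beta]$, summed over ordered pairs sharing a variable, including $\alpha=\beta$. Then $\Pr[X\le\mu/2]\le e^{-\mu^2/8\bar\Delta}$.

**Queries.** Segments let us estimate sums over neighborhoods in $H$.

**Lemma 2.3.** Let $D$ be a scale and $\delta:=D^{-1/2}$. Let $g:V\times V\to[0,D^{-0.6}]$ be computable from the current memory, and put $g(v):=\sum_{u\in N_H(v)}g(v,u)$. Using one segment and $n$ counters, we can compute powers of two $\hat g(v)$ such that w.h.p., for all $v$,
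$$g(v)\le\hat g(v)\le4g(v)+\delta.$$

*Proof.* Let $y$ be $1/(2t)$ times the sum of $g(v,u)$ over the edges $uv$ in the segment. Conditioned on the past, $y$ and $g(v)$ have the same mean $\mu$. Each is a sum of independent terms of size at most $D^{-0.59}$, so w.h.p. both are within $\mu/10+\delta/20$ of $\mu$. Round $5y/4+\delta/8$ up to a power of two. ∎

We call this operation a *query* and its answers *estimates*. The next lemma transfers upper bounds from $H$ to $G$.

**Lemma 2.4.** W.h.p., all nonnegative vectors $x,y$ satisfy
$$y^\top A_Gx\le3\,y^\top Ax+200\,n\,\|x\|_\infty\|y\|_\infty .$$

*Proof.* Every vector in $[0,1]^V$ is an average of $0/1$ vectors, so it suffices to treat those. Let $q=y^\top A_Gx$, and assume $q>200n$. Then $y^\top Ax$ is a sum of independent terms in $[0,2]$ with mean $q/2$. It is below $q/3$ with probability at most $e^{-q/72}$. Take a union bound over the $4^n$ pairs. ∎

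We use polynomially many segments, and from now on assume that the events of Lemmas 2.3 and 2.4 hold.

### 2.2 The Sample-and-Greedy Round

Fix a partition $V_1,\dots,V_K$ of $V$ and an independent set $I$. A vertex is *alive* if it is not in $I\cup N_G(I)$. The following is the round of [ACG+15], with a separate rate for each part.

> **Algorithm 1: $\mathrm{Round}(\alpha)$.** Sample each alive vertex of $V_k$ independently with probability $D_k^{-\alpha}$. In one pass, store the edges among sampled vertices. Add sampled vertices to $I$ greedily in a fixed order. In a second pass, recompute the alive set.

**Lemma 2.5.** W.h.p., after $\mathrm{Round}(\alpha)$, every alive vertex has $O(D_k^\alpha\log n)$ alive neighbors in $V_k$, for every $k$.

*Proof.* Reveal whether a vertex is sampled only at its turn. A neighbor of $v$ in $V_k$ that is alive at its turn joins $I$ with probability $D_k^{-\alpha}$. So $v$ survives with $d$ or more alive neighbors in $V_k$ with probability at most $(1-D_k^{-\alpha})^d$. ∎

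## 3 Finding Large Sparse Sets Early On

This section proves the dichotomy. Either a set has no large sparse subset, or three segments find one.

**Lemma 3.1.** Let $D$ be a scale and let $Y\subseteq V$ satisfy $e_G(Y)\le4nD$. Algorithm 2 uses three segments and $\widetilde O(n)$ space, and w.h.p. both of the following hold.

1. If it returns a set $C$, then $C\subseteq Y$, $|C|\ge n/(40D^\gamma)$ and $e_H(C)\le nD^{0.85}$.
2. If some $C^*\subseteq Y$ with $|C^*|\ge n/D^\gamma$ induces maximum degree at most $D^{0.6}$ in $G$, then it returns a set.

The algorithm describes a sparse set by a small fingerprint and tries all fingerprints on a sample. This idea comes from the container method [KW82] and from property testing [GGR98, BS23, Set25]. The parameters are
$$s=D^\gamma,\quad\Delta=D^{1.02},\quad p=D^{-0.7},\quad\pi=D^{-0.51},\quad h_1=D^{0.72},\quad h_2=16sh_1.$$

> **Algorithm 2: $\mathrm{Search}(Y,D)$.**
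>
> 1. Let $Y'$ consist of the vertices of $Y$ with at most $t\Delta/2$ edges to $Y$ in the first segment. Let $t'\in[t,2t]$ be the probability that an edge still unread falls in the second segment. It has the same probability of falling in the third.
> 2. Sample $S\subseteq Y'$ at rate $p$, and $T\subseteq Y'\setminus S$ at rate $\pi$. A *fingerprint* is a pair $F=(F_1,F_2)$ of subsets of $S$. A vertex of $Y'\setminus S$ *passes* $F$ in a segment if that segment has at most $2pt'h_i$ edges from it to $F_i$, for $i=1,2$.
> 3. Store the edges of the second segment inside $S\cup T$. *Accept* $F$ if at least $\pi n/(8s)$ vertices of $T$ pass it and at most $\pi^2t'nD^{0.84}$ stored edges join two such vertices.
> 4. If no fingerprint is accepted, return nothing. Otherwise fix an accepted $F$, and return the set $C$ of vertices of $Y'\setminus(S\cup T)$ that pass it in the third segment.

*Proof of Lemma 3.1.* Let $R$ be the graph on $Y'$ of edges unread after the first segment. It contains $H[Y']$. By Chernoff, w.h.p. $R$ has maximum degree at most $\Delta$, and every vertex of $Y\setminus Y'$ has $\deg_G(v,Y)>\Delta/8$. Hence $|Y\setminus Y'|\le64nD^{-0.02}\le n/(4s)$.

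W.h.p. we also have $|S|\le2pn$ and $|T|\le2\pi n$, and each vertex has at most $8D^{0.5}$ stored edges. So at most $n$ edges are stored. Step 4 needs only counters.

**Proof of part 2.** Let $C'=C^*\cap Y'$, so that $|C'|\ge3n/(4s)$. Define
$$X=\{v\in Y':\deg_R(v,C')\le4h_1\}.$$
Then $\sum_{v\in C'}\deg_R(v,X)\le4h_1n$. So at least $n/(2s)$ vertices of $C'$ have $\deg_R(v,X)\le h_2$. Call them *good*.

Consider $F=(S\cap C',S\cap X)$. For $v\notin S$, the two counts in step 2 are binomial with success probability $pt'$, on $\deg_R(v,C')$ and $\deg_R(v,X)$ trials. Since $pt'h_1\ge D^{0.01}$, w.h.p. every good vertex outside $S$ passes, and every passing vertex lies in
$$X^*=\{v\in X:\deg_R(v,X)\le4h_2\}.$$
W.h.p., $T$ contains at least $\pi n/(8s)$ good vertices, and each vertex of $X^*$ has at most $8\pi t'h_2$ stored edges to $X^*\cap T$. Thus at most $16\pi^2t'nh_2\le\pi^2t'nD^{0.84}$ stored edges join passing vertices, and $F$ is accepted.

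**Proof of part 1.** Fix $S$ and a fingerprint $F$. Let $q_v$ be the probability that $v\in Y'\setminus S$ passes $F$ in the second segment, which is also the probability for the third. Within one segment these events are independent over $v$, since they depend on disjoint sets of edges. Put
$$\mu_1=\sum_{v\in Y'\setminus S}q_v,\qquad\mu_2=\sum_{uv\in R[Y'\setminus S]}q_uq_v.$$

If $\mu_1<n/(16s)$, then by Chernoff $F$ is accepted with probability at most $e^{-\pi n/(48s)}$.

Suppose $\mu_2>2nD^{0.84}$. The edge count in step 3 is $\sum_{uv}\eta_u\eta_v\zeta_{uv}$. Here $\eta_v$ indicates that $v$ is in $T$ and passes, $\zeta_{uv}$ indicates that $uv$ is in the segment, and all these variables are independent. The mean is $\mu=\pi^2t'\mu_2\ge2nD^{-0.19}$, and
$$\bar\Delta\le\mu(1+2\Delta\pi t')\le5D^{0.5}\mu.$$
By Proposition 2.2, $F$ is accepted with probability at most $\exp(-nD^{-0.69}/20)$.

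There are at most $4^{2nD^{-0.7}}$ fingerprints. So w.h.p. every accepted one has $\mu_1\ge n/(16s)$ and $\mu_2\le2nD^{0.84}$.

The choice of $F$ does not depend on the times of the edges between $S$ and $Y'\setminus(S\cup T)$. Given $S,T,F$, the vertices of $Y'\setminus(S\cup T)$ therefore join $C$ independently with probabilities $q_v$. Since $\mu_1-|T|\ge n/(20s)$, we get $|C|\ge n/(40s)$ w.h.p.

Finally let $d_v=\sum_{u\in N_R(v)\setminus S}q_u\le\Delta$. W.h.p., $\deg_R(v,C)\le2d_v+O(\log n)$ for every $v$, and $\sum_{v\in C}d_v\le4\mu_2+O(\Delta\log n)$. As $\Delta\le nD^{0.03}$,
$$2e_R(C)\le8\mu_2+O((n+\Delta)\log n)\le nD^{0.85}.\qquad∎$$

## 4 Dominating the Sparse Sets via Augmentation

Throughout this section, $D$ is a scale, and $W\subseteq V$ is partitioned into $\chi\le D^{0.001}$ *classes* $C$, each with $e_H(C)\le nD^{0.9}$. The graph $G[W]$ may be dense. We show how to dominate almost all of $W$, apart from a known sparse set.

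**Definition 4.1.** A *plan* is a sequence of *steps* $(Q,z)$ with $Q\subseteq V$ and $z\in[0,1]^V$. To *execute* it, start with $I=\emptyset$. At each step, sample a set $S$ containing each $u$ independently with probability $z_u$, and set
$$I\leftarrow\big((I\setminus Q)\cup S\big)\setminus N_G(S).$$
Here $N_G(S)$ is the set of all vertices with a neighbor in $S$. Vertices of $Q$ are *dropped*, and vertices of $N_G(S)$ are *hit*. The set $I$ is always independent.

### 4.1 Planning One Scale

We use the constants
$$\kappa=2^{24},\quad\theta=1/\kappa,\quad\kappa_0=2^{48},\quad\Lambda=2^{73},\quad\Gamma=2^{98},\quad\rho=1-2^{-51}.$$

The planner keeps a *price* vector $a\ge0$ and a *weight* vector $w\in[0,1]^V$. Informally, $w_v$ bounds the probability that $v$ still needs attention, and $a_u$ bounds the expected number of vertices relying on $u$.

A *flow* is a nonnegative function $f$ on ordered pairs $(v,u)$ with $uv\in H$. We write $\mathrm{out}(v)=\sum_uf(v,u)$, $\mathrm{in}(u)=\sum_vf(v,u)$ and $|f|=\sum_v\mathrm{out}(v)$. Flows are stored as formulas that can be evaluated on any given edge.

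The next lemma supplies one step. We prove it in Section 4.2.

**Lemma 4.2.** Let $nD^{-0.01}\le N\le n$ and $\sigma\ge D$. Suppose $w$ is supported on $W$ and
$$N/2\le|w|\le N,\qquad\|a\|_\infty\le D^{0.06},\qquad a^\top Aa\le\sigma N/\Lambda.$$
With $O(\chi\log^2n)$ queries we can compute a step $(Q,z)$, a price $a'$, a set $X\subseteq W$, and a flow $f$ described by $O(\log n)$ vectors. Either $X=\emptyset$ or $f=0$, and:

- **(a)** $\theta f(v,u)\le w_vz_u$, $\ \mathrm{out}(v)\le w_v$, and $z\le a'/\sigma$;
- **(b)** $a'_u\ge a_u\mathbf 1[u\notin Q]+\theta\,\mathrm{in}(u)+w_u\mathbf 1[u\in X]$;
- **(c)** $a'^\top Aa'\le\Gamma\sigma N/(2\Lambda)$ and $\|a'\|_\infty\le\Gamma\max\{\|a\|_\infty,D^{0.01}\}$;
- **(d)** $w(X)+\theta|f|/8-4a(Q)-48\,a'^\top Az\ge2^{-26}\theta N$.

Part (d) says that the weight taken care of exceeds the damage done by drops and hits. We iterate the lemma and record who relies on whom in a *ledger* $c(v,u)$. It is defined on edges of $H$ and on pairs $(v,v)$.

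> **Algorithm 3: $\mathrm{Block}(D,W,a)$.** Start with $w=\mathbf 1_W$ and $c=0$. Let $J=\lfloor10^{-6}\log D\rfloor$. For $j=0,\dots,J-1$, put $N=\rho^jn$ and $\sigma=\Lambda\Gamma^jD$. If $|w|\ge N/2$, do the following.
>
> 1. Apply Lemma 4.2 and append $(Q,z)$ to the plan.
> 2. Let $c'(v,u)=c(v,u)\mathbf 1[u\notin Q]+\theta f(v,u)$ for $u\ne v$, and $c'(v,v)=c(v,v)\mathbf 1[v\notin Q]+w_v\mathbf 1[v\in X]$.
> 3. Let $\varphi_u$ be the minimum of $1$ and three times the estimate of $(Az)_u$.
> 4. Let $r_v$ be $c(v,v)\mathbf 1[v\in Q]$ plus the estimate of $\sum_{u\in N_H(v)}\big(c(v,u)\mathbf 1[u\in Q]+c'(v,u)\varphi_u\big)$.
> 5. For $v\in W$, let $w'_v=\min\{1,\ w_v\mathbf 1[v\notin X]-\theta(\widehat{\mathrm{out}}(v)-\delta)/8+r_v\}$. Replace $(a,w,c)$ by $(a',w',c')$.
>
> Output the price $a^+=D^{4\gamma}a$.

**Lemma 4.3.** Suppose the input price satisfies $a^\top Aa\le nD$ and $\|a\|_\infty\le D^{0.05}$. Then $a^+$ satisfies the same bounds with $D^{1.01}$ in place of $D$. At the end $|w|\le nD^{-8\gamma}$, and every step satisfies
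$$a(Q)+a'^\top A_Gz\le n.\tag{1}$$

*Proof.* Note that $\Gamma^J\le D^{0.0001}$ and $D^{-0.01}\le\rho^J\le D^{-8\gamma}$. We claim that before iteration $j$,
$$|w|\le\rho^jn,\qquad a^\top Aa\le(\Gamma\rho)^jnD,\qquad\|a\|_\infty\le\Gamma^jD^{0.05},\qquad\sum_vc(v,u)\le a_u.$$
The last sum includes $v=u$. These bounds give the hypotheses of Lemma 4.2. With (a), they also show that every queried function is at most $D^{-0.6}$.

A skipped iteration preserves the claim. In a performed iteration, the last three bounds follow from (b) and (c). For the first, use $\varphi_u\le12(Az)_u+3\delta$ and the ledger bound to get
$$\sum_vr_v\le4a(Q)+48\,a'^\top Az+12\delta|a'|+n\delta.$$
By (d),
$$|w'|\le N-2^{-26}\theta N+O(nD^{-0.4})\le\rho N.$$
Also $w'\ge0$, because $\widehat{\mathrm{out}}(v)-\delta\le4\,\mathrm{out}(v)$. This proves the claim.

The bounds on $a^+$ follow from $1.0001+8\gamma\le1.01$ and $0.0501+4\gamma\le0.0505$. Finally, (d) gives $4a(Q)+48a'^\top Az\le n$. Since $\|a'\|_\infty\|z\|_\infty\le D^{-0.88}$, Lemma 2.4 yields (1). ∎

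We now turn to the execution. Consider a plan made of blocks at consecutive scales, each receiving the price output by the previous one. It has $O(\log n)$ steps in total. By (b), the price of a vertex never decreases unless the vertex is dropped.

**Lemma 4.4.** Fix one block of such a plan, with scale $D$, set $W$ and output price $a^+$. The expected number of vertices $v\in W$ that have $a^+_v<1$ and no neighbor in the final set $I$ is at most $nD^{-3\gamma}$.

*Proof.* For the analysis only, give each $v\in W$ a state during this block: *free*, *settled*, *lost*, or *held by* a neighbor $u$. All vertices start free. A step changes the states as follows.

1. A free vertex in $X$ becomes settled. Each pair $(v,u)$ with $u\in S$ is *activated* independently with probability $\theta f(v,u)/(w_vz_u)$, where $0/0=0$. A free vertex $v$ with an activated pair $(v,u)$ becomes held by one such $u$.
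2. A vertex becomes free if before this step it was held by a vertex of $Q$, or was settled and lies in $Q$.
3. If $u$ is hit, the vertices it now holds become free with probability $\min\{1,\varphi_u/\Pr[u\text{ is hit}]\}$. Otherwise they become lost for the rest of the block.

After every step, the holder of a held vertex is in $I$. We show by induction that
$$\Pr[v\text{ free}]\le w_v,\qquad\Pr[v\text{ held by }u]\le c(v,u),\qquad\Pr[v\text{ settled}]\le c(v,v).$$

The pairs $(v,u)$ are activated independently over $u$, with probabilities $\theta f(v,u)/w_v$. This gives the last two bounds for $c'$.

These probabilities sum to $x=\theta\,\mathrm{out}(v)/w_v\le1$, so some pair is activated with probability at least $x/2$. Thus $v$ is free after rule 1 with probability at most $w_v\mathbf 1[v\notin X]-\theta\,\mathrm{out}(v)/2$.

Next consider the event that $v$ was held by $u\notin Q$, or that $v$ was free and $(v,u)$ is activated. It has probability at most $c'(v,u)$. It is independent of whether $u$ is hit, which depends only on the sampling of the neighbors of $u$. So rules 2 and 3 free $v$ with probability at most $r_v$. Together with step 5 of Algorithm 3, this completes the induction.

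By the same independence, the expected number of vertices lost in one step is at most
$$\sum_ua'_u\,\big((A_Gz)_u-3(Az)_u\big)^+\le200n\|a'\|_\infty\|z\|_\infty\le nD^{-0.8}.$$
Here we applied Lemma 2.4 to the restriction of $a'$ to the positive terms.

At the end of the block, the expected number of free vertices is at most $nD^{-8\gamma}$, and that of lost vertices is at most $JnD^{-0.8}$. A vertex with $a_v^+<1$ is settled with probability at most $c(v,v)\le D^{-4\gamma}a_v^+<D^{-4\gamma}$.

It remains to count held vertices whose holder leaves $I$ in a later block. In expectation, $u$ holds at most $D^{-4\gamma}a^+_u$ vertices, and later samples are independent of this number. The price of $u$ stays at least $a_u^+$ until $u$ is first dropped. Hence a later step removes the holders of at most
$$D^{-4\gamma}\big(a(Q)+a'^\top A_Gz\big)\le nD^{-4\gamma}$$
further vertices in expectation, by (1). There are $O(\log n)$ later steps. The four contributions sum to $O(nD^{-4\gamma}\log n)\le nD^{-3\gamma}$. ∎

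### 4.2 Proof of Lemma 4.2

For a vector $b\ge0$, define the *load* of $v$ and the *service* of $b$ by
$$\lambda_v(b)=(Ab)_v/\sigma,\qquad\mathrm{srv}_w(b)=\sum_vw_v\min\{1,\lambda_v(b)\}.$$
For $\beta\ge1$, a *$(w,b,\beta)$-flow* is a flow with
$$f(v,u)\le w_vb_u/\sigma,\qquad\mathrm{out}(v)\le w_v,\qquad\mathrm{in}(u)\le\beta b_u.$$
We need a routine that finds a large flow together with a small cut. It is proved in Section 4.3.

**Lemma 4.5.** Let $\|b\|_\infty\le D^{0.1}$. With $O(\log n)$ queries, a routine $\mathrm{Pour}(w,b,\beta)$ computes a $(w,b,\beta)$-flow $f$, described by $O(\log n)$ vectors, and a set $Q$ such that:

1. $\mathrm{in}(u)\ge\beta b_u/5$ for all $u\in Q$;
2. $\mathrm{srv}_w(b|_{V\setminus Q})\le20|f|$;
3. every $(w,b,\beta)$-flow has value at most $25|f|$.

Run $\mathrm{Pour}(w,a,\kappa_0)$ to get $(f_0,Q_0)$, and let $F$ be the sum of the estimates of its outflows. Then $|f_0|\le F\le4|f_0|+n\delta$.

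#### The Priced Vertices Can Serve Much Weight

Suppose $F\ge N/1000$, so that $|f_0|\ge N/5000$. Output
$$Q=X=\emptyset,\qquad f=f_0,\qquad z=\theta a/\sigma,\qquad a'=(1+\kappa_0)a.$$
Parts (a) to (c) are immediate. The left side of (d) is at least
$$\theta N/40000-48\theta(1+\kappa_0)N/\Lambda\ge2^{-26}\theta N.$$

#### The Priced Vertices Can Serve Little Weight

Now suppose $F<N/1000$. We output $Q=Q_0$. By Lemma 4.5,
$$a(Q)\le\frac N{200\kappa_0},\qquad\mathrm{srv}_w(a|_{V\setminus Q})\le\frac N{50}.\tag{2}$$
So after a cheap drop, most of the weight has small load. We draw new priced vertices from that weight.

Start with $b=a|_{V\setminus Q}$. We add vectors called *pieces* to $b$, and write $M$ for their total mass. While $M<\theta N/2000$, do the following.

1. Let $Z$ be the set of vertices whose estimated load $\lambda_v(b)$ is at most $1$.
2. Remove the supports of earlier pieces from $Z$, and intersect the rest with the class that gives the largest weight. Let $p$ be $w$ restricted to this intersection.
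3. Run $\mathrm{Pour}(w|_Z,p,\kappa)$, obtaining a set $Q'$. If $p(Q')>|p|/2$, replace $p$ by $4p|_{Q'}$ and repeat this item. We call this a *growth*.
4. Add the piece $p|_{V\setminus Q'}$ to $b$.

A piece is *plain* if no growth occurred, and *grown* otherwise. A plain piece equals $w$ on its support, and a grown piece is at least $w$ there.

**Claim 4.6.** Every piece $p$, with its set $Z$, satisfies:

1. $N/(8\chi)\le|p|\le N$ and $\|p\|_\infty\le16\chi^2$, and it takes at most $\log(4\chi)$ growths;
2. $\mathrm{srv}_{w|_Z}(p)\le40\kappa|p|$;
3. if $p$ is grown, there is a $(w|_Z,p,\kappa)$-flow $f_p$ with $|f_p|\ge\kappa|p|/20$.

*Proof.* Assume the claim for earlier pieces. Let $\Psi(b)=\sum_vw_v\min\{1,5\lambda_v(b)\}$. A vertex outside $Z$ has load at least $1/5$, so $w(V\setminus Z)\le\Psi(b)$.

Initially $\Psi\le N/10$ by (2). Adding a piece changes only the terms in its set $Z$, so by part 2 it raises $\Psi$ by at most $200\kappa|p|$. Hence $\Psi\le N/10+200\kappa M\le N/5$. The earlier supports have weight at most $M\le N/20$. Thus the vector chosen in item 2 has mass at least $N/(4\chi)$.

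Right after a growth, the flow just computed delivers at least $\kappa p_u/20$ to each $u$, where $p$ is the new vector. This gives $|p|\le20|w|/\kappa\le N$. Restricting the flow of the last growth to the support of the final piece proves part 3.

Each growth at least doubles the mass and multiplies entries by at most $4$. So there are at most $\log(4\chi)$ growths, and all entries stay at most $16\chi^2$. Item 4 keeps at least half the mass, which proves part 1.

For part 2, the last call to $\mathrm{Pour}$ finds a flow of value at most $\kappa$ times the mass of its input vector. That mass is at most twice the mass of the piece. Apply Lemma 4.5(2). ∎

There are therefore at most $\chi+1$ pieces, which gives the bound on queries. At the end, $\theta N/2000\le M\le2N$. We output $a'=b$.

Let $P$ be the sum of the pieces. Each piece $p$ is supported on its set $Z$, so $p^\top Ab\le\sigma|p|$ for the vector $b$ just before $p$ was added. The pieces have disjoint supports, each inside one class, so
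$$\sum_pp^\top Ap\le(16\chi^2)^2\cdot2\chi nD^{0.9}\le\sigma M.$$
Expanding the products piece by piece gives
$$a'^\top AP\le3\sigma M,\qquad a'^\top Aa'\le a^\top Aa+3\sigma M\le7\sigma N.\tag{3}$$
Also $\|a'\|_\infty\le\|a\|_\infty+16\chi^2$, so (c) holds.

**Plain pieces have mass at least $M/2$.** Let $X$ be the union of their supports, and let $f=0$ and $z=0$. Parts (a) and (b) are immediate. Since $w(X)\ge\theta N/4000$, part (d) follows from (2).

**Grown pieces have mass at least $M/2$.** Let $P'$ be their sum. In $\sum_pf_p$, the outflow of $v$ is at most $w_v\sum\min\{1,\lambda_v(p)\}$, summed over the grown pieces whose set $Z$ contains $v$. All but the last of these pieces have total load at most $1$ on $v$. So the outflow is at most $2w_v$.

Thus $\frac12\sum_pf_p$ is a $(w,P',\kappa)$-flow of value at least $\kappa M/80$. By Lemma 4.5(3), $\mathrm{Pour}(w,P',\kappa)$ returns a flow $f$ with $|f|\ge\kappa M/2000$. Output this flow, with $X=\emptyset$ and $z=\theta P'/\sigma$.

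Parts (a) and (b) hold because $\theta\kappa=1$. By (2) and (3), the left side of (d) is at least
$$\frac M{16000}-144\,\theta M-\frac N{50\kappa_0}\ \ge\ \frac M{20000}-\frac N{50\kappa_0}\ \ge\ 2^{-26}\theta N.$$
This proves Lemma 4.2. ∎

### 4.3 Proof of Lemma 4.5

The routine is a simple form of proportional allocation (cf. [AZM18]). Give every vertex a budget $\beta$, and start with $Q=\emptyset$. Repeat the following for $L=\lceil2\log n\rceil$ rounds.

1. Let $\ell_v$ be the maximum of $1$ and the estimate of $\lambda_v(b|_{V\setminus Q})$. Each $v$ offers $w_vb_u/(L\ell_v\sigma)$ to each neighbor $u\notin Q$ in $H$.
2. Let $\hat o_u$ be the estimate of $o_u=\sum_{v\in N_H(u)}w_v/(L\ell_v\sigma)$. Each $u\notin Q$ accepts the fraction $\xi_u=\min\{1,\mathrm{budget}_u/\hat o_u\}$ of every offer, and pays $\xi_u\hat o_u$ from its budget. If its budget reaches zero, it joins $Q$.

Let $f$ be the total accepted. Each round contributes a function of $v$ times a function of $u$, so $2L$ vectors describe $f$.

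In one round, $v$ offers at most $w_v/L$ in total and at most $w_vb_u/(L\sigma)$ to $u$. Summing over rounds, $\mathrm{in}(u)=b_u\sum\xi_uo_u\le\beta b_u$. So $f$ is a $(w,b,\beta)$-flow. If $u\in Q$, then $\sum\xi_u\hat o_u=\beta$, and hence
$$\mathrm{in}(u)\ge b_u(\beta-L\delta)/4\ge\beta b_u/5.$$
This is part 1.

Fix $v$. Let $\lambda^i$ be its load from vertices outside $Q$ before round $i$, and let $m^i=\max\{1,\lambda^i\}$. In round $i$ we have $\ell_v\le5m^i$, and vertices that remain outside $Q$ accept in full. So $v$ sends at least $w_v\lambda^{i+1}/(5Lm^i)$ in that round.

The sequence $m^i$ is nonincreasing and lies in $[1,n]$. Therefore $m^{i+1}\ge m^i/2$ in at least $L/2$ rounds. In each of them,
$$\lambda^{i+1}/m^i\ge\min\{1,\lambda^{i+1}\}/2\ge\min\{1,\lambda^{L+1}\}/2.$$
Thus $\mathrm{out}(v)\ge w_v\min\{1,\lambda^{L+1}\}/20$, which gives part 2.

Finally, any $(w,b,\beta)$-flow sends at most $\beta b(Q)\le5|f|$ into $Q$. It sends at most $\mathrm{srv}_w(b|_{V\setminus Q})\le20|f|$ elsewhere. This is part 3. ∎

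## 5 A Constant-Pass Algorithm

We now prove Theorem 1. Phase I builds a plan during the random-order pass. Phase II executes it and finishes with sample-and-greedy.

### 5.1 The Algorithm

For each $k\le K-2$ we keep a set $W_k$, partitioned into classes and initially empty. Let $a^{(k)}$ be the price entering scale $k$, with $a^{(1)}=0$. Define
$$P_k=\{v:a^{(k)}_v\ge1\}\quad\text{for }k<K,\qquad P_K=V.$$

> **Algorithm 4: Random-order MIS.**
>
> **Phase I.** Start at stage $1$. At stage $k\le K$:
>
> 1. If $k\ge3$, run $\mathrm{Search}(P_k\setminus W_{k-2},D_k)$. If it returns a set, add that set to $W_{k-2}$ as a new class, discard the blocks at scales $k-2$ and higher, and go to stage $k-2$.
> 2. Otherwise, if $k\le K-2$, run $\mathrm{Block}(D_k,W_k,a^{(k)})$ and call its output $a^{(k+1)}$. In either case, continue to stage $k+1$.
>
> After stage $K$, put each vertex $v$ in $V_k$ for the least $k$ with $v\in P_k\cap P_{k+1}\cap\dots\cap P_K$.
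>
> **Phase II.**
>
> 3. Execute the plan formed by the remaining blocks, and compute the alive set.
> 4. Run $\mathrm{Round}(\alpha_i)$ for $i=1,\dots,77$, where $\alpha_1=1$, $\alpha_2=1/2$, and $\alpha_{i+1}=\max\{0,(\alpha_i-\gamma)/2\}$ for $i\ge2$. Output $I$.

From $i=2$ on, $\alpha_i+\gamma$ halves each time until $\alpha_i$ reaches $0$, so $\alpha_{77}=0$. The last round therefore samples every alive vertex, and any run that finishes outputs an MIS. It remains to bound the resources.

### 5.2 Analysis of Phase I

**Lemma 5.1.** W.h.p., Phase I ends before time $1/2$, uses $\widetilde O(n)$ space, and guarantees the following. Let $U_k=V_k\setminus W_{k-2}$ for $k\ge3$.

1. $e_G(V_1\cup\dots\cup V_k)\le4nD_k$ for every $k$.
2. For $k\ge3$, every subset of $U_k$ inducing maximum degree at most $D_k^{0.6}$ in $G$ has fewer than $nD_k^{-\gamma}$ vertices.
3. For $k\ge3$, the expected number of vertices of $V_k\setminus U_k$ alive after executing the plan is at most $nD_k^{-2\gamma}$.

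*Proof.* We first check, by induction over the run, that every subroutine's hypotheses hold.

Lemma 4.3 gives $e_H(P_k)\le nD_k$ for $k<K$, so $e_G(P_k)\le4nD_k$ by Lemma 2.4. For $k=K$ the same bound follows from $D_K\ge n$. Hence Lemma 3.1 applies to every search.

Each class of $W_k$ then has at most $nD_{k+2}^{0.85}\le nD_k^{0.9}$ edges of $H$, and at least $n/(40D_{k+2}^\gamma)$ vertices. The classes are disjoint and never removed, so $W_k$ gets at most $D_k^{2\gamma}$ of them. Hence Section 4 applies to every block.

Stage $k$ is revisited only after a class is added to some $W_i$ with $i\le k$. So it is visited at most $1+KD_k^{2\gamma}\le D_k^{3\gamma}$ times. Each visit uses $O(D_k^{2\gamma}\log^3n)\le D_k^{3\gamma}$ segments. The total time is at most
$$\sum_kD_k^{6\gamma-0.01}<1/2.$$

Apart from the working space of a search, we store the classes, the prices $a^{(k)}$, the current plan and the ledger of the current block. These form $O(\log^2n)$ vectors.

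Part 1 holds because $V_1\cup\dots\cup V_k\subseteq P_k$.

For part 2, the last search at stage $k$ returned nothing. It was run on the final set $P_k\setminus W_{k-2}$, since any later change to that set would cause another visit. This set contains $U_k$, so Lemma 3.1(2) applies.

For part 3, the minimality of $k$ gives $V_k\cap P_{k-1}=\emptyset$. Thus every $v\in V_k\setminus U_k$ lies in $W_{k-2}$ and has $a_v^{(k-1)}<1$. Lemma 4.4, applied to block $k-2$, bounds the expectation by $nD_{k-2}^{-3\gamma}\le nD_k^{-2\gamma}$. ∎

### 5.3 Analysis of Phase II

Fix an outcome of Phase I for which Lemma 5.1 and the earlier high-probability events hold. The order of the stream plays no further role.

**Executing the plan.** Draw the samples $S_j$ for all steps $(Q_j,z_j)$ in advance. In one pass, store an edge $uv$ if, for some $i\le j$,
$$u\in S_i,\qquad v\in S_j,\qquad u\notin Q_{i+1}\cup\dots\cup Q_j.$$
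These edges determine the execution. One more pass finds the alive set.

Let $a'_j$ be the price after step $j$. For $u$ as above, Lemma 4.2(a) and (b) give $(z_i)_u\le(a'_j)_u$. So by (1), each pair $(i,j)$ contributes at most $(a'_j)^\top A_Gz_j\le n$ edges in expectation. The total is $O(n\log^2n)$.

By Lemma 5.1(3) and Markov's inequality, with probability at least $1-\sum_kD_k^{-\gamma}=1-o(1)$, every set $V_k\setminus U_k$ with $k\ge3$ has at most $nD_k^{-\gamma}$ alive vertices. Assume this, together with the events of Lemma 2.5.

**The rounds.** Let $Z_k$ be the current alive part of $V_k$, and let $e_{k\ell}$ be the number of edges between $Z_k$ and $Z_\ell$. It suffices to show that before round $i$,
$$e_{k\ell}\le\widetilde O(n)\cdot(D_kD_\ell)^{\alpha_i}\quad\text{for all }k,\ell.\tag{4}$$
The round then stores $K^2\cdot\widetilde O(n)=\widetilde O(n)$ edges in expectation.

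For $i=1$, (4) follows from Lemma 5.1(1). After round 1, Lemma 2.5 gives
$$e_{k\ell}=O(n\log n)\cdot\min\{D_k,D_\ell\},$$
which implies (4) for $i=2$.

After round 2, the set $Z_k$ induces maximum degree $O(D_k^{1/2}\log n)\le D_k^{0.6}$. By Lemma 5.1(2), $|Z_k\cap U_k|<nD_k^{-\gamma}$ for $k\ge3$. So from then on,
$$|Z_k|\le\widetilde O(n)\cdot D_k^{-\gamma}.$$
This also holds for $k\le2$, where $D_k^\gamma\le\log^{11}n$.

After any round $i\ge2$, Lemma 2.5 and a geometric mean now give
$$e_{k\ell}\le O(\log n)\cdot\min\big\{|Z_k|D_\ell^{\alpha_i},\ |Z_\ell|D_k^{\alpha_i}\big\}\le\widetilde O(n)\cdot(D_kD_\ell)^{(\alpha_i-\gamma)/2}.$$
This is (4) for $i+1$.

*Proof of Theorem 1.* By Markov's inequality, Phase II stays within a suitable $\widetilde O(n)$ space bound with probability at least $1/2$. Run $O(\log n)$ independent copies of it in the same passes, and abort any copy that exceeds the bound. W.h.p. some copy finishes, and its output is an MIS. Likewise, abort Phase I if it exceeds its space or time bound.

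We use one pass to count the edges, one for Phase I, two to execute the plan, and two for each of the $77$ rounds. This is $158$ passes in total. ∎
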